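\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{assump}{Assumption}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\la}{\lessapprox}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

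\begin{document}
\title{Transition Threshold for Strictly Monotone Vortices in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2D Navier--Stokes equations on $\R^2$ with small viscosity $\nu$, near a radial vortex whose vorticity is strictly decreasing and has a Gaussian tail. The Lamb--Oseen vortex is the main example. We prove that smooth localized perturbations of size $\nu^{1/3}|\log\nu|^{-C}$ follow the linear dynamics for all time, with inviscid damping and enhanced dissipation. Up to logarithms, the flow becomes axisymmetric on the time scale $\nu^{-1/3}$, and on the scale $\nu^{-1/2}$ at the center of the vortex. No spectral condition is assumed.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}
Let $\omega(t',x')$ be the vorticity of a solution of the Navier--Stokes equations on $\R^2$ with viscosity $\nu$. Since vortices spread by diffusion, we use the self-similar variables
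\[
\omega(t',x')=\frac{W(t,x)}{1+\nu t'},\qquad x=\frac{x'}{\sqrt{1+\nu t'}},\qquad t=\frac{\log(1+\nu t')}{\nu}.
\]
The two times agree to leading order while $t\ll\nu^{-1}$. The equation becomes
\begin{equation}\label{NS}
\p_tW+U\cdot\nabla W=\nu\cL W,\qquad U=\nabla^\perp\Delta^{-1}W,\qquad \cL=\Delta+\tfrac12x\cdot\nabla+1 .
\end{equation}
Let $(r,\theta)$ be polar coordinates. A radial solution $\bar W$ satisfies $\p_t\bar W=\nu\cL\bar W$ and rotates with angular velocity $\bar\Omega(t,r)=r^{-2}\int_0^r\bar W\rho\,d\rho$. The multiples of $G=e^{-r^2/4}$ are the steady states known as Lamb--Oseen vortices. If $W=\bar W+w$ and $u=\nabla^\perp\Delta^{-1}w$, then
\begin{equation}\label{pert}
\p_tw+\bar\Omega\,\p_\theta w+u\cdot\nabla\bar W+u\cdot\nabla w=\nu\cL w,\qquad w(0)=w_{\rm in}.
\end{equation}
Equation \eqref{NS} is globally well posed in the space $X$ with norm $\|w\|_X=\|G^{-1/2}w\|_{L^2}$, and every solution tends to a multiple of $G$ \cite{GW}, \cite[Proposition 1.1]{Ga}. This convergence takes place on the slow scale $t\sim\nu^{-1}$. Our subject is the much faster return to axisymmetry.

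\subsection{Statement and Discussion of Main Result}
The transition threshold problem asks how small a perturbation must be, as a power of $\nu$, for inviscid damping and enhanced dissipation to govern its evolution. The results closest to ours are the following.
\begin{itemize}
\item Couette flow: size $\nu^{1/2}$ suffices by \cite{BVW}, and size $\nu^{1/3}$ suffices in Sobolev spaces by \cite{MZ,WZ1}. See \cite{WZ2} for a channel.
\item Spectrally stable monotone shear flows: size $\nu^{1/2}$ suffices by \cite{LZ}. Beekie and He \cite{BH} reach $\nu^{1/3}$ in $H^s$, $s\ge2$, for $t\le c\nu^{-1}$. See \cite{LSZ} for no-slip walls.
\item Circular flows: the Taylor--Couette flow, whose vorticity is constant, is treated in \cite{AHL}. Inviscid damping for the linearized Euler equations at monotone vortices is proved in \cite{BCV,IJ}.
\item Lamb--Oseen vortex: Gallay \cite{Ga}, using the resolvent bound of Li, Wei and Zhang \cite{LWZ}, allows size $\nu^{5/6}/|\log\nu|$ in $X$ and obtains axisymmetrization in time $\nu^{-2/3}|\log\nu|$.
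\end{itemize}
Thus the theory for vortices is well behind the theory for shear flows. It also falls short of the relaxation times predicted by formal asymptotics, which are $\nu^{-1/3}$ in the body of the vortex \cite{Lu,BL} and $\nu^{-1/2}$ at its center \cite{BBG}; this gap is discussed in \cite{Ga}. We prove that the exponent $1/3$ of \cite{BH} holds for vortices, globally in time, and that the nonlinear flow relaxes on the predicted time scales.

\begin{assump}\label{as}
The profile $\bar W_{\rm in}$ is radial, tends to $0$ at infinity, and satisfies $-\p_r\bar W_{\rm in}=rGh_{\rm in}$. Regarded as a radial function on $\R^4$, $h_{\rm in}$ satisfies, for some $\sigma_0\in(0,1)$,
\[
h_{\rm in}\ge\sigma_0,\qquad \|\nabla^jh_{\rm in}\|_{L^\infty}\le1/\sigma_0\quad(0\le j\le8).
\]
\end{assump}

\begin{remark}\label{rem:OU}
Write $-\p_r\bar W(t)=rGh(t)$. Then $\p_th=\nu(\Delta-\frac12y\cdot\nabla)h$ on $\R^4$. By Mehler's formula, Assumption \ref{as} holds at all times with the same $\sigma_0$. Moreover, $|\p_th|\lesssim\nu\br r$ and $|h(t,r)-h_\infty|\lesssim e^{-\nu t/2}\br r$ for a constant $h_\infty>0$.
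\end{remark}

We write $f=\sum_kf_k(r)e^{ik\theta}$ and $f_{\ne}=f-f_0$, and we let $u_{\ne}$ be the velocity generated by $w_{\ne}$. Put $\Omega=\bar\Omega(0,\cdot)$ and $L=\log(1/\nu)$. Let $w^E$ solve the linearized Euler equation at $\bar W_{\rm in}$ with data $w_{\rm in}$, and set
\begin{equation}\label{wlin}
w^{\rm lin}(t)=\sum_{k\ne0}d_k(t,r)\,w_k^E(t,r)e^{ik\theta},\qquad d_k=\exp\Big(-\frac{\nu k^2\,\Omega'(r)^2\,t^3}{3}\Big).
\end{equation}

\begin{theorem}\label{main}
There is an absolute constant $C_0$, and for each $\sigma_0$ there is $\nu_0>0$, with the following property. Let $\nu<\nu_0$ and let $\bar W_{\rm in}$ satisfy Assumption \ref{as}. Suppose that $w_{\rm in}$ has zero mean on every circle $|x|=r$, that $\int xw_{\rm in}\,dx=0$, and that
\[
\epsilon:=\|G^{-1}w_{\rm in}\|_{W^{10,\infty}(\R^2)}\le\nu^{1/3}L^{-C_0}.
\]
Then the solution of \eqref{pert} satisfies the following for all $t\ge0$.
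\begin{enumerate}
\item Stability:
\[
\|w(t)\|_X\lesssim_{\sigma_0}\epsilon,\qquad \|w(t)-w^{\rm lin}(t)\|_X\le L^{C_0}\nu^{1/6}\epsilon .
\]
\item Enhanced dissipation:
\[
\|w_{\ne}(t)\|_X\le L^{C_0}\epsilon\Big[\big(\br{\nu^{1/3}t}^{-3}+\nu^{1/6}\big)\exp\big(-L^{-C_0}\nu^{1/2}t\big)+e^{-L^2/100}\Big].
\]
\item Inviscid damping:
\[
\|u_{\ne}\|_{L^2([t,\infty)\times\R^2)}\le L^{C_0}\epsilon\big(\br t^{-1/2}+\nu^{1/6}\big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The radial part of a perturbation is absorbed in $\bar W_{\rm in}$, and it may be much larger than $\nu^{1/3}$. In particular, the theorem covers all data $W_{\rm in}=G(1+f)$ with center of vorticity at the origin and $\|f\|_{W^{10,\infty}}\le c\nu^{1/3}L^{-C_0}$. The moment condition, also imposed in \cite{Ga}, is conserved. It removes the translation mode, which is not damped by mixing.
\end{remark}

\begin{remark}
The time scale $\nu^{-1/3}$ is sharp. Indeed, the linearized Euler flow conserves a norm equivalent to that of $X$ on each mode. So by (1), a perturbation of fixed shape keeps a size comparable to $\epsilon$ for $t\le\nu^{-1/3}$. The last term in (2) is smaller than every power of $\nu$ and accounts for the far field.
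\end{remark}

\begin{remark}
Our data are smoother and more localized than those of \cite{Ga}, so Theorem \ref{main} does not contain that result. We do not prove instability above $\nu^{1/3}$, and we have not optimized the logarithm or the number of derivatives.
\end{remark}

\subsection{Outline and Main Challenges}
Mixing makes $\nabla w$ grow like $\epsilon t$ until the time $\nu^{-1/3}$. The resulting echoes are therefore weak when $\epsilon\ll\nu^{1/3}$. Three difficulties arise in turning this observation into a proof.
\begin{itemize}
\item The shear rate $r|\Omega'|\sim r^2$ degenerates at the center. There the nonlocal term $u\cdot\nabla\bar W$ is as strong as the shear, at every scale.
\item For $r\lesssim\nu^{1/4}$ diffusion dominates shear. Scaling then suggests that an error measured in $L^2$ must be smaller than $\nu^{3/4}$, which is beyond the accuracy of \eqref{wlin}.
\item Echoes are controlled by Fourier multipliers, and these do not commute with the nonlinear transport.
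\end{itemize}
We deal with them as follows.
\begin{itemize}
\item We remove the nonlocal term by a wave operator, as was done for shear flows in \cite{WZZ,LZ}. For $|k|=1$ it is the explicit operator of \cite{LWZ}. For $|k|\ge2$ we construct it by Kato's theory \cite{Ka}. We then show, by commuting with a dilation-type vector field (compare \cite{WZZhu}), that it preserves the regularity of oscillating profiles, uniformly in their frequency and down to $r=0$.
\item As in \cite{WZ2,CJWZ}, we subtract an approximate solution. We measure the error in an energy built from a resolvent of the linearized Euler operator. This energy is conserved by the linear inviscid flow and is equivalent to the norm $\|w/r\|_{L^2}$, regularized near the center. In this norm an error of size $\nu^{1/2}$ is admissible.
\item On each dyadic annulus we use one family of multipliers, in the spirit of \cite{WZ1,BH}, for inviscid damping, enhanced dissipation and echoes. The multipliers are truncated at the viscous frequency and gain one angular derivative. The transport then needs no commutator estimate.
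\end{itemize}

\section{Notation and Coordinate System}

\subsection{Coordinate System}
We freeze the background at time $0$. Later we do the same at other times, and by Remark \ref{rem:OU} all estimates are uniform in this choice. Set
\[
q=Gh_{\rm in},\quad g=q^{1/2},\quad p=-\Omega'/r,\quad \Omega_c=\Omega|_{r=0},\quad v=\Omega_c-\Omega,\quad s=\log r,\quad \mu=\p_sv=r^2p .
\]
Since $(r^3\Omega')'=-r^3q$, we have $p(r)=\int_0^1\sigma^3q(\sigma r)\,d\sigma$. Hence, for $j\le8$,
\[
p\approx\br r^{-4},\quad v\approx\min(r^2,1),\quad |\p_s^jp|\lesssim p,\quad |\p_s^jg|\lesssim\br r^{2j}g,\quad |g'|\lesssim\br rg .
\]
The drift of the background is described by $\Omega_d=\bar\Omega(t)-\Omega$ and $q_d=Gh(t)-q$. These satisfy
\begin{equation}\label{drift}
|q_d|\lesssim\nu t\br rq,\qquad |\Omega_d|\lesssim\nu t,\qquad |\Omega_d(t,r)-\Omega_d(t,0)|\lesssim\nu t\,v .
\end{equation}
Write $w=gF$. Let $u[F]$ be the velocity of $gF$, and let $\psi[F]=(-\Delta)^{-1}(gF_{\ne})$. Then $ru_r=\p_\theta\psi$, and for $k\ne0$,
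\[
\psi_k=\G_k(r^2gF_k),\qquad \G_k=(k^2-\p_s^2)^{-1},\qquad \G_k(s,s')=\frac{e^{-|k||s-s'|}}{2|k|}.
\]
Define $KF=g\psi[F]$ and $H=\Omega-K$. Both are self-adjoint on $L^2$ and act mode by mode. By Hardy's inequality, on the mode $k\neq0$,
\begin{equation}\label{Kform}
0\le\br{Kf,f}\le k^{-2}\|rgf\|^2\lesssim\br{vf,f}.
\end{equation}
Equation \eqref{pert} now reads
\begin{equation}\label{Feq}
\p_tF+\p_\theta HF+\Omega_d\p_\theta F-q_dg^{-1}\p_\theta\psi[F]+\cT_{u[F]}F=\nu\cL_gF ,
\end{equation}
where $\cT_VF=g^{-1}V\cdot\nabla(gF)$ and $\cL_g=g^{-1}\cL g$. The operator $\cL_g$ equals $\Delta-r^2/16$ plus a first order operator with bounded coefficients.

\subsection{Notations}
\begin{enumerate}
\item Constants in $\lesssim$ and $\approx$ depend only on $\sigma_0$. We write $A\la B$ if $A\le L^CB$ for $\nu<\nu_0(\sigma_0)$, with an absolute exponent $C$. A factor is \emph{negligible} if it is at most $\nu^{-C}e^{-L^2/32}$.
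\item $\|\cdot\|$ and $\br{\cdot,\cdot}$ refer to $L^2(\R^2)$, or to $L^2(r\,dr)$ for a single mode. We also use
\[
\|f\|_{H^\sigma_k}=\|(\max(k^2,1)-\p_s^2)^{\sigma/2}f\|_{L^2(ds)},\qquad \|V\|_{\cU}=\sup_r\br r^2\|V(r,\cdot)\|_{L^2_\theta}.
\]
Thus $\|f\|_{H^1_k}\approx\|\nabla(fe^{ik\theta})\|$ for $k\ne0$.
\item The weights are $\vr_\delta=(v+\delta^2)^{1/2}\approx\min(1,r+\delta)$, for $0\le\delta\le1$. We set
\[
\kappa=L^{-C_1},\quad r_*=\nu^{1/4},\quad r_\kappa=\kappa^{-1/2}r_*,\quad \vr_*=\vr_{r_*},\quad \vr=\vr_{r_\kappa},\quad \vt(t)=\br{\nu^{1/3}t}^{-1},
\]
and $\|w\|_Y=\|w/\min(1,r+r_\kappa)\|_X\approx\|F/\vr\|$. The constant $C_1$ is fixed in Section \ref{sec:close}. The exponents hidden in $\la$ in Lemmas \ref{lem:ell}--\ref{lem:reac} and in Sections \ref{sec:en}--\ref{sec:mult} do not depend on it.
\item Fix an even $\zeta\in C_c^\infty((-2,2);[0,1])$ with $\zeta=1$ on $[-1,1]$. Put $\chi_i=\zeta(r/(2^iL))$ for $0\le i\le3$, so that $\chi_{i+1}\chi_i=\chi_i$. By \eqref{Kform}, the operators $\p_\theta K(1-\chi_i)$ and $\p_\theta[K,\chi_i]$ are negligible on $L^2$.
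\item Put $r_j=2^j$, $\varphi_j=\zeta(r/r_j)-\zeta(2r/r_j)$ and $J=\{j:r_*\le r_j\le16L\}$. There is a cutoff $\varphi_*$, supported in $r\le2r_*$, with $\varphi_*+\sum_{j\in J}\varphi_j=1$ for $r\le8L$. Since $|J|\lesssim L$, sums over $J$ are harmless.
\end{enumerate}

\section{Bootstrap and Key Linear Estimates}
Let $A=(v/\mu)\p_s$. Then $Av=v$ and $v/\mu\approx\br r^2$. Let $\mathsf e=rg$.

\begin{proposition}[Wave operator]\label{pro:W}
For each $k\ne0$ there is an operator $\W=\W_k$ on $L^2(r\,dr)$ with $\W H=\Omega\W$ and $\W\W^*=I$. If $|k|\ge2$, it is unitary. If $|k|=1$, then $H\mathsf e=0$ and $\W^*\W$ is the orthogonal projection onto $\mathsf e^\perp$. Uniformly in $k$, $B\in\{\W,\W^*\}$ and $\delta\in[r_*,1]$,
\begin{equation}\label{W1}
\|\vr_\delta^{\pm1}Bf\|\lesssim\|\vr_\delta^{\pm1}f\|,\qquad \|e^{r^2/32}(B-I)f\|\lesssim\|f\|,
\end{equation}
\begin{equation}\label{W2}
\|\varpi Bf\|\la\|\varpi f\|,\qquad \|\varpi A(e^{i\tau\Omega}Bf)\|\la\|\varpi A(e^{i\tau\Omega}f)\|+\|\varpi f\|.
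\end{equation}
In \eqref{W2}, either $\varpi=(\vr_0\vr_\delta)^{-1}$ and $\tau\in\R$ is arbitrary, or $\varpi=\vr_\delta/\vr_0$ and $\tau=0$.
\end{proposition}

We set $\W_0=I$. Let $B'=\chi_iB\chi_{i'}$. On the supports of the cutoffs, $A$ and $\vr_0$ agree with $\p_s$ and $r$ up to powers of $L$. So \eqref{W2} and interpolation give, for $0\le\sigma\le1$ and every integer $\xi$,
\begin{equation}\label{W3}
\|\vr_\delta^{-1}e^{i\tau\Omega}B'f\|_{H^\sigma_\xi}\la\|\vr_\delta^{-1}e^{i\tau\Omega}f\|_{H^\sigma_\xi},\qquad \|\vr_\delta B'f\|_{H^\sigma_\xi}\la\|\vr_\delta f\|_{H^\sigma_\xi}.
\end{equation}
By duality for the measure $r\,dr=r^2ds$,
\begin{equation}\label{W4}
\|r^2\vr_\delta e^{i\tau\Omega}B'f\|_{H^{-\sigma}_\xi}\la\|r^2\vr_\delta e^{i\tau\Omega}f\|_{H^{-\sigma}_\xi},\qquad \|r^2\vr_\delta^{-1}B'f\|_{H^{-\sigma}_\xi}\la\|r^2\vr_\delta^{-1}f\|_{H^{-\sigma}_\xi}.
\end{equation}

We split $F=\Theta+F^*$, with the \emph{linear profile} $\Theta=\chi_0w^{\rm lin}/g$ and the \emph{auxiliary profile} $F^*$. Let $-S_1-\dv S_2$ be the error made by $\Theta$ in \eqref{Feq}. Then $F^*$ solves the following equation, with $V=u[F]$:
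\begin{equation}\label{aux}
\p_tF^*+\p_\theta(H+\Omega_d(t,0))F^*=\nu\cL_gF^*-\mathfrak T+\mathfrak R,
\end{equation}
\[
\mathfrak T=(\Omega_d-\Omega_d(t,0))\p_\theta F^*+\cT_VF^*,\qquad
\mathfrak R=-\cT_{u[F^*]}\Theta+q_dg^{-1}\p_\theta\psi[F^*]+S_1+\dv S_2 .
\]
On an interval $[0,T]$ we measure the solution and the data by
\begin{align*}
\cE&=\|F^*/\vr\|_{L^\infty L^2}+\nu^{1/2}\|(\nabla F^*,rF^*)/\vr\|_{L^2L^2},\\
\cS&=\|F^*(0)/\vr\|+\|S_1/\vr\|_{L^1L^2}+\nu^{-1/2}\|S_2/\vr\|_{L^2L^2}+\Big\|\int xgF^*dx\Big\|_{L^2_t}.
\end{align*}

\begin{proposition}[Linear profile]\label{pro:lin}
Let $\epsilon\le\nu^{1/3}$. On $[0,\nu^{-1/2}]$ we have
\begin{equation}\label{form}
\Theta=\chi_0\sum_{l\ne0}e^{il(\theta-\Omega t)}a_l(t,r),
\end{equation}
where
\[
\vt^{-3/2}\|a_l\|_{H^1_l}+\|\vr_*^{-1}a_l\|_{H^1_l}\la\epsilon\, l^{-8},\qquad \|\br r^2u[\Theta]\|_{L^\infty}\la\epsilon\br t^{-1},\qquad \cS\la\nu^{1/6}\epsilon .
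\]
For all $t\ge0$, $\|w^{\rm lin}\|_X\la\epsilon(\vt^3+\nu^{1/2})$, and $\|(1-\chi_0)w^{\rm lin}\|_X$ is a negligible multiple of $\epsilon$.
\end{proposition}

The next statement regards \eqref{aux} as a linear equation, with $V$, $\Theta$, $S_1$, $S_2$ given.

\begin{proposition}[Auxiliary estimate]\label{pro:aux}
There is an absolute $C_1$ for which the following holds. Let $F^*$ solve \eqref{aux} on $[0,T]$ with $\cE<\infty$. Assume:
\begin{itemize}
\item[(H1)] $V=V_1+V_2+\Omega_3(t,r)x^\perp$ is a sum of divergence-free fields, with
\[
\nu^{-1/3}\|V_1\|_{L^1L^\infty}+\nu^{-1/3}\|rV_1\|_{L^1L^\infty}+\nu^{-1/2}\|V_2\|_{L^2\cU}+\|\Omega_3\|_{L^1L^\infty}\le\kappa .
\]
\item[(H2)] $\Theta$ has the form \eqref{form}, with $\vt^{-3/2}\|a_l\|_{H^1_l}+\|\vr^{-1}a_l\|_{H^1_l}\le\kappa\nu^{1/3}l^{-4}$.
\item[(H3)] Either $T\le\nu^{-1/2}$, or $T\le\nu^{-0.51}$ and the radial mode $F_0^*$ vanishes. In the second case, \eqref{aux} need only hold on the nonzero modes.
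\end{itemize}
Then
\[
\cE+\nu^{1/4}\|\chi_1F^*/\vr\|_{L^2L^2}+\|u[F^*_{\ne}]\|_{L^2\cU}\la\cS .
\]
\end{proposition}

The last two propositions are obtained by bootstrap, under the hypotheses of Theorem \ref{main}.

\begin{proposition}[Short time]\label{pro:short}
On $[0,\nu^{-1/2}]$ we have $\cE+\|u[F_{\ne}^*]\|_{L^2\cU}\la\nu^{1/6}\epsilon$.
\end{proposition}

\begin{proposition}[Long time]\label{pro:long}
There is an absolute $C_2$ for which the following holds. Let $T_1=\nu^{-1/2}L^{C_2}$, $t_n=\nu^{-1/2}+nT_1$ and $I_n=[t_n,t_{n+1}]$. If $t_n\le\nu^{-2}$, then
\[
\sup_{I_n}\|w_{\ne}\|_Y+\|u_{\ne}\|_{L^2(I_n;\cU)}\la\big(2^{-n}\nu^{1/6}+e^{-L^2/50}\big)\epsilon,\qquad \sup_{I_n}\|w_0\|_Y\la\nu^{1/6}\epsilon .
\]
For $t\ge\nu^{-2}$ we have $\|w(t)\|_X\le e^{-L^2/60}e^{-c\nu(t-\nu^{-2})}\epsilon$, with $c=c(\sigma_0)>0$.
\end{proposition}

Theorem \ref{main} follows from Propositions \ref{pro:lin}, \ref{pro:short} and \ref{pro:long}. Here we use that $\|V\|\lesssim\|V\|_{\cU}$, that $\|u_{\ne}\|\lesssim\|w\|_X$, and that $\|w^{\rm lin}\|_X\lesssim\epsilon$ because $H$ is self-adjoint. Propositions \ref{pro:aux}--\ref{pro:long} are proved in Section \ref{sec:energy}, and Propositions \ref{pro:W} and \ref{pro:lin} in Section \ref{sec:linear}.

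\section{Preliminaries}

\subsection{Elliptic Lemmas}
For $\delta\in[r_*,1]$, consider the kernel
\begin{equation}\label{schur}
e^{-|s-s'|}\big(1+\vr_\delta(s')/\vr_\delta(s)\big).
\end{equation}
It is bounded by $C\exp(-|[s,s']\setminus[\log\delta,0]|)$, where $[s,s']$ is the interval between $s$ and $s'$. By Schur's test, its norm on $L^2(ds)$ is $O(L)$.

\begin{lemma}\label{lem:ell}
Let $k\ne0$ and $M_k=\|r^2\vr^{-1}\chi_1F_k\|_{H_k^{-1/2}}+\nu^5\|F_k\|$. Let $u_k$ be the $k$-th mode of $(u_r,u_\theta)$, where $u=u[F]$. Then
\begin{equation}\label{ell1}
|k|^{1/2}\|\vr^{-1}\psi_k\|_{H^1_k}\la M_k,\qquad \|\br r^2u_k\|_{L^\infty}\la\kappa^{-1/2}\big(M_k+\nu^{1/2}\|\vr^{-1}F_k\|_{H^1_k}\big).
\end{equation}
If $F_k=\chi_0e^{-ik\Omega t}a$ and $0\le t\le\nu^{-1/2}$, then
\begin{equation}\label{ell2}
\|\br r^2u_k\|_{L^\infty}\la\br t^{-1}\|\vr_*^{-1}a\|_{H^1_k}.
\end{equation}
Finally,
\begin{equation}\label{ell3}
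|u[F_0]|\lesssim\vr\,\|F_0/\vr\|,\qquad \|\p_\theta\psi\|_{L^\infty}\lesssim\min\big(L\|F_{\ne}\|+\nu^{10}\|\nabla F_{\ne}\|,\ \|\nabla F_{\ne}\|\big).
\end{equation}
\end{lemma}

\begin{proof}
For all $i,j\in\mathbb Z$, the operator $\varphi_i\G_k\varphi_j:H^{-1}_k\to H^1_k$ has norm $O(2^{-|i-j|})$. The discrete form of \eqref{schur} gives $\|\vr^{-1}\G_kf\|_{H^1_k}\lesssim L\|\vr^{-1}f\|_{H^{-1}_k}$. The contribution of $(1-\chi_1)F_k$ is negligible, and the first bound follows.

Each component of $\br r^2u_k(r)$ has the form $\int\Gamma(s')\,r'^2gF_k\,ds'$. Here $\Gamma$ is $\br r^2(2r)^{-1}e^{-|k||s-s'|}$ times a unimodular factor that is constant on each side of $s'=s$. Thus $|\Gamma|\lesssim\br{r'}^2/r'$. On the support of $\varphi_j$, the total variation of $\Gamma$ and the integral of $|k\Gamma|$ are both $O(\br{r_j}^2/r_j)$. So for $j\in J$, the Fourier transform of $\varphi_j\Gamma g\vr$ in $s'$ is $\la\kappa^{-1/2}(k^2+\eta^2)^{-1/2}$. Apply Parseval's identity and Cauchy--Schwarz, separately on $|\eta|\le\nu^{-20}$ and on its complement. This bounds the contribution of $\varphi_j\chi_1F_k$ by $L^C\kappa^{-1/2}M_k$. The contribution of $\varphi_*F_k$ is at most $C\int_0^{2r_*}|F_k|\,dr'\lesssim r_*r_\kappa\|\vr^{-1}F_k\|_{H^1_k}$. This proves \eqref{ell1}.

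For \eqref{ell2}, the block $\varphi_*$ contributes $O(r_*^2)\|\vr_*^{-1}a\|_{H^1_k}$, and $r_*^2\lesssim\br t^{-1}$. On the other blocks, if $t\ge1$, write $r'^2e^{-ik\Omega t}=(iktp)^{-1}\p_{s'}e^{-ik\Omega t}$ and integrate by parts. The variation bound on $\Gamma$ and the inequality $r_j^{-1}\lesssim\vr_*(r_j)^{-1}$ give the claim. For $t\le1$ no integration by parts is needed.

The first bound in \eqref{ell3} is Cauchy--Schwarz in the formula $|u[F_0]|=r^{-1}|\int_0^rgF_0\rho\,d\rho|$. For the second, sum the bound $|k\psi_k|\lesssim|k|^{-1/2}\min(\|F_k\|,|k|^{-1}\|F_k\|_{H^1_k})$ over $k$, splitting at $|k|=\nu^{-10}$.
\end{proof}

\subsection{The Radial Flow}
\begin{lemma}\label{lem:heat}
For all $\tau\ge0$, $\|e^{\tau\cL}w\|_Y\la\|w\|_Y$.
\end{lemma}
\begin{proof}
The operator $G^{-1/2}e^{\tau\cL}G^{1/2}$ is a contraction on $L^2$, and its kernel is dominated by that of $e^{\tau/2}e^{\tau\Delta}$. Let $\tau\le1$. Since $\vr$ is Lipschitz,
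\[
\vr^{-1}e^{\tau\Delta}|f|\le e^{\tau\Delta}|f/\vr|+C\vr^{-1}\tau^{1/2}e^{2\tau\Delta}|f/\vr| .
\]
Now $\tau^{1/2}e^{2\tau\Delta}$ maps $L^2$ boundedly to $L^2\cap L^\infty$, and $\|\vr^{-1}\|_{L^2(r\le1)}\lesssim L^{1/2}$. For $\tau\ge1$, use the contraction up to time $\tau-1$ and then the same smoothing.
\end{proof}

\section{Energy Structures of the Auxiliary Equation}\label{sec:energy}
In Sections \ref{sec:norms}--\ref{sec:mult} we assume (H1)--(H3) and write $F$ for $F^*$. Define $\tilde F_n=\W_n(\chi_1F_n)$. Let $\vt_0=1$ and $\vt_l=\vt$ for $l\ne0$, and set
\[
D_l^2=\int_0^T\vt_l\sum_{n\ne l}\|r^2\vr^{-1}e^{il\Omega t}\chi_2\tilde F_n\|^2_{H^{-1/2}_{n-l}}dt,\qquad D=\sup_{l\in\mathbb Z}\frac{D_l}{\br l},\qquad \cN=\cE+D+\cS .
\]
These quantities are finite because $\cE$ is. The norm $D_0$ measures inviscid damping. For $l\ne0$, $D_l$ measures the resonance with the $l$-th mode of $\Theta$.

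\subsection{The Velocity and the Enhanced Dissipation}\label{sec:norms}
\begin{lemma}\label{lem:N}
We have
\begin{gather}
\sum_{k\ne0}|k|\int_0^T\|\vr^{-1}\psi_k\|_{H^1_k}^2dt\la\cN^2,\qquad \|u[F_{\ne}]\|_{L^2\cU}\la\kappa^{-1/2}\cN,\label{N1}\\
\|(r+r_*)^{1/3}\chi_1F_{\ne}/\vr\|_{L^2L^2}\la\nu^{-1/6}\cN,\qquad \|\chi_1F/\vr\|_{L^2L^2}\la\nu^{-1/4}\cN.\label{N2}
\end{gather}
\end{lemma}
\begin{proof}
By Proposition \ref{pro:W},
\begin{equation}\label{inv}
\chi_1F_k=\W^*\tilde F_k+\lambda_k\mathsf e,
\end{equation}
where $\lambda_k=0$ unless $|k|=1$. Up to a negligible multiple of $\|F\|$, the coefficients $\lambda_{\pm1}$ are bounded by $C|\int xgF|$. So $\|\lambda_{\pm1}\|_{L^2_t}\lesssim\cN$. By \eqref{W1}, $(1-\chi_2)\tilde F$ is a negligible multiple of $\|F\|$ in $L^2$. The second bound in \eqref{W4} then gives $\sum_{k\ne0}\int M_k^2dt\la\cN^2$, and \eqref{N1} follows from \eqref{ell1}.

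For $b=\varphi_j\chi_1F_k/\vr$, interpolation gives
\[
r_j^{8/3}\|b\|_{L^2(ds)}^2\le\big(r_j^4\|b\|_{H_k^{-1/2}}^2\big)^{2/3}\|b\|_{H^1_k}^{2/3}\le\nu^{-1/3}\big(r_j^4\|b\|^2_{H_k^{-1/2}}+\nu\|b\|_{H^1_k}^2\big).
\]
On the block $\varphi_*$ use $r_*^{8/3}=\nu^{2/3}$ instead. This proves the first bound in \eqref{N2}. It implies the second for $F_{\ne}$. For $F_0$, use (H3).
\end{proof}

\subsection{The Estimate of $\mathfrak T$}
\begin{lemma}\label{lem:tr}
For every $\Phi$,
\[
\int_0^T|\br{\mathfrak T,\chi_1\Phi}|\,dt\la\kappa\cN\sup_t\big(\|\vr\br{\p_\theta}\Phi\|+\nu^{1/3}\|\vr\nabla(\chi_1\Phi)\|\big).
\]
\end{lemma}
\begin{proof}
Integration by parts gives
\[
|\br{\cT_{V_1}F,\chi_1\Phi}|\la\|V_1\|_{L^\infty}\|F/\vr\|\big(\|\vr\nabla(\chi_1\Phi)\|+\|\vr\Phi\|\big).
\]
H\"older's inequality on circles and the embedding $H^1_\theta\subset L^\infty_\theta$ give
\[
|\br{\cT_{V_2}F,\chi_1\Phi}|\lesssim\|V_2\|_{\cU}\|(\nabla F,F)/\vr\|\,\|\vr\br{\p_\theta}\Phi\|.
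\]
In the two azimuthal terms we move $\p_\theta$ onto $\Phi$. The term with $\Omega_3$ is then bounded by (H1). By \eqref{drift} and \eqref{N2}, the drift term contributes at most
\[
C\nu T^{3/2}\|v\chi_1F_{\ne}/\vr\|_{L^2L^2}\sup_t\|\vr\p_\theta\Phi\|\la\nu^{5/6}T^{3/2}\cN\sup_t\|\vr\p_\theta\Phi\|.
\]
Finally, $\nu^{5/6}T^{3/2}\le\nu^{0.06}\le\kappa$.
\end{proof}

\subsection{The Estimate of $\mathfrak R$}
Define
\[
[\Phi]^2=\sup_{l\ne0}\,l^{-2}\int_0^T\vt\sum_{n\ne l}\|r^2\vr\,e^{il\Omega t}\chi_0\Phi_n\|^2_{H^{-1/2}_{n-l}}dt .
\]
\begin{lemma}\label{lem:reac}
For every $\Phi$,
\[
\int_0^T|\br{\mathfrak R,\Phi}|\,dt\la(\kappa\cN+\cS)\big(\|\vr\Phi\|_{L^\infty L^2}+\nu^{1/2}\|\vr\nabla\Phi\|_{L^2L^2}+[\Phi]\big).
\]
\end{lemma}
\begin{proof}
The terms $S_1$ and $S_2$ are bounded by the definition of $\cS$. By \eqref{drift} and \eqref{N1},
\[
\|\vr^{-1}q_dg^{-1}\p_\theta\psi\|_{L^1L^2}\la\nu T^{3/2}\kappa^{-1/2}\cN\le\kappa\cN .
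\]
By \eqref{ell3} and (H2), the radial part of $F$ gives
\[
\|\vr^{-1}\cT_{u[F_0]}\Theta\|_{L^1L^2}\lesssim\cE\int_0^T\sum_l\|a_l\|_{H^1_l}dt\lesssim\kappa\cE .
\]
For $u=u[F_{\ne}]$ we have
\begin{equation}\label{split}
\cT_u\Theta=\sum_le^{il(\theta-\Omega t)}\Big[u_r\frac{\p_r(g\chi_0a_l)}{g}+il\frac{u_\theta}r\chi_0a_l\Big]+\sum_le^{il(\theta-\Omega t)}\,ilt\,p\chi_0a_l\,\p_\theta\psi .
\end{equation}
After division by $\vr$, the first sum is bounded in $L^1L^2$ by
\[
L^CT^{1/2}\|u\|_{L^2\cU}\,\kappa\nu^{1/3}\la\nu^{0.07}\cN\le\kappa\cN .
\]
The second sum is the echo term. Its pairing with $\Phi$ is at most
\[
C\sum_{l\ne0}\sum_{k\ne0}|l|\,t\,|k|\,\|\vr^{-1}pa_l\psi_k\|_{H^1_k}\|r^2\vr\,e^{il\Omega t}\chi_0\Phi_{k+l}\|_{H^{-1}_k}.
\]
We use three facts:
\begin{itemize}
\item multiplication by $pa_l$ has norm $O(\|a_l\|_{H^1_l})$ on $H^1_k$;
\item $t\|a_l\|_{H^1_l}\le\kappa\vt^{1/2}l^{-4}$, by (H2);
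\item $\|\cdot\|_{H^{-1}_k}\le|k|^{-1/2}\|\cdot\|_{H_k^{-1/2}}$.
\end{itemize}
Cauchy--Schwarz in $(t,k)$ and \eqref{N1} then bound the time integral by $L^C\kappa\cN[\Phi]\sum_ll^{-2}$.
\end{proof}

\subsection{The Estimate of $\cE$}\label{sec:en}
Let
\[
Z=(\vr^2+K)^{-1}F=(\Omega_c+r_\kappa^2-H)^{-1}F,\qquad E=\br{F,Z}.
\]
By \eqref{Kform}, $E\approx\|F/\vr\|^2\approx\|\vr Z\|^2$. The resolvent commutes with $H$ and with $\p_\theta$, so
\begin{equation}\label{dE}
\tfrac12E'=\br{\nu\cL_gF-\mathfrak T+\mathfrak R,Z}.
\end{equation}
Write $Z=\vr^{-2}F-Z'$, where $Z'=\vr^{-2}g\Psi$ and $\Psi=\psi[Z]$. The function $\Psi$ has no radial part, and it solves $(-\Delta+q\vr^{-2})\Psi=g\vr^{-2}F_{\ne}$. By Hardy's inequality, $\|\nabla\Psi\|\lesssim\|\br rgF/\vr\|$. Set $\mathfrak d=r_\kappa^{-1}\|\chi_1F/\vr\|+\|F/\vr\|$. Then
\begin{equation}\label{Zp}
\|\br r\vr\br{\p_\theta}Z'\|\lesssim\|F/\vr\|,\qquad \|F/\vr^2\|+\|\vr\nabla Z'\|\lesssim\mathfrak d .
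\end{equation}
Since $\nu r_\kappa^{-2}=\kappa\nu^{1/2}$, the bound \eqref{N2} gives
\begin{equation}\label{dd}
\nu\int_0^T\mathfrak d^2dt\la\kappa\cN^2 .
\end{equation}

\emph{Diffusion.} Integration by parts and \eqref{Zp} give
\[
\br{\cL_gF,Z}\le-c\|(\nabla F,rF)/\vr\|^2+C\mathfrak d^2 .
\]

\emph{Transport.} The azimuthal terms of $\mathfrak T$ vanish when paired with $\vr^{-2}F$. The other terms give
\[
\int(V_1+V_2)_r\Big(\frac{\vr'}{\vr}+\frac{g'}g\Big)\Big|\frac F\vr\Big|^2dx .
\]
The part with $V_1$ is at most $Cr_\kappa^{-1}\|\br rV_1\|_{L^\infty}E$, and $r_\kappa^{-1}\le\nu^{-1/3}$. For $V_2$, use $\|F\|_{L^\infty_\theta}\lesssim|F_0|+r\|\nabla F\|_{L^2_\theta}$ and $r\lesssim\br r\vr$. This part is then at most $C\|V_2\|_{\cU}E^{1/2}(\|\nabla F/\vr\|+\mathfrak d)$. Both time integrals are $\la\kappa\cN^2$.

Next, $\mathfrak d\lesssim\nu^{-1/3}\cE$. So Lemma \ref{lem:tr} and \eqref{Zp} give $\int|\br{\mathfrak T,\chi_1Z'}|\,dt\la\kappa\cN^2$. The pairing with $(1-\chi_1)Z'$ is negligible, because $Z'$ contains the factor $g$.

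\emph{Reaction.} By \eqref{Zp} and \eqref{dd}, $\nu^{1/2}\|\vr\nabla Z\|_{L^2L^2}\la\cN$. To estimate $[Z]$, note that
\[
\chi_0(\vr^2+K)^{-1}(1-\chi_1)F=-\chi_0(\vr^2+K)^{-1}K\vr^{-2}(1-\chi_1)F
\]
is negligible. By \eqref{inv} and the intertwining relation, we have up to negligible terms
\[
\chi_0Z_n=\chi_0\W^*\big(\vr^{-2}\chi_2\tilde F_n\big)+(\Omega_c+r_\kappa^2)^{-1}\lambda_n\chi_0\mathsf e .
\]
The first bound in \eqref{W4} yields $[Z]\la\cN$, so Lemma \ref{lem:reac} applies.

Integrating \eqref{dE}, we conclude that
\begin{equation}\label{Eest}
\cE^2\la\kappa\cN^2+\cS\cN .
\end{equation}

\subsection{The Estimate of $D$}\label{sec:mult}
Fix $l\in\mathbb Z$. We estimate $D_l$ block by block.

On the block $\varphi_*$ we have $\|r^2\vr^{-1}\varphi_*\tilde F_n\|_{L^2(ds)}\lesssim r_*^2\|\vr^{-1}\chi_2\tilde F_n\|_{H^1_n}$. By \eqref{W3}, and by (H3) when $n=0$,
\begin{equation}\label{dis}
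\nu\int_0^T\sum_{n\ne0}\|\vr^{-1}\chi_2\tilde F_n\|_{H^1_n}^2dt+\nu\int_0^T\|\p_s(\vr^{-1}\tilde F_0)\|^2_{L^2(ds)}dt+r_*^2\int_0^T\|\tilde F_0/\vr\|^2dt\la\cE^2 .
\end{equation}
Since $r_*^4=\nu$, the block $\varphi_*$ contributes $\la\cE^2$ to $D_l^2$. For $n=0$ we use here the last term of \eqref{dis} directly.

Now fix $j\in J$. We use the coordinate $y=v/r_j^2$ and the unknown
\[
f_n=\frac{r_j}{\vr(r_j)}\,\varphi_j\chi_2\tilde F_n ,
\]
extended by zero to $y\in\R$. On the support of $\varphi_j$, the change of variable $s\mapsto y$ preserves the norms $H^\sigma_\xi$, $|\sigma|\le1$, up to powers of $L$. By \eqref{W1} and \eqref{dis},
\begin{equation}\label{fb}
\sum_n\|f_n\|_{L^2(dy)}^2\la\cE^2,\qquad \frac\nu{r_j^2}\int_0^T\sum_n\|f_n\|^2_{H^1_n(dy)}dt\la\cE^2 .
\end{equation}
Let $\eta$ be the Fourier variable dual to $y$. Multiply \eqref{aux} by $\chi_1$ and apply $\W$. Since $\Omega=\Omega_c-r_j^2y$, we get
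\[
\p_t\hat f_n+nr_j^2\p_\eta\hat f_n+in\big(\Omega_c+\Omega_d(t,0)\big)\hat f_n=\hat h_n,
\]
\[
h=\frac{r_j\varphi_j\chi_2}{\vr(r_j)}\,\W\Big(\chi_1(\nu\cL_gF-\mathfrak T+\mathfrak R)-\p_\theta[K,\chi_1]F\Big).
\]
Let $N=L\nu^{-1/3}r_j^{4/3}$ and $k=n-l$. Define $m=0$ if $k=0$, and otherwise
\[
m(t,n,\eta)=\frac{\vt_l}{k}\,\operatorname{arsinh}\Big(\frac{\eta-lr_j^2t}{|k|}\Big)\,\zeta\Big(\frac{\vt_l\,\eta}{N\br l}\Big).
\]
We have $t\vt\le\nu^{-1/3}$ and $r_j\le16L$. Hence $2|l|r_j^2t\le N\br l/\vt_l$, and therefore
\begin{equation}\label{mb}
|m|\la\br l,\qquad \br n|m|\la\br l^2,\qquad |\eta m|\la N\br l^2 .
\end{equation}
Where the cutoff in $m$ differs from $1$, we have $|\eta|\ge N$ and $|\eta-lr_j^2t|\ge|\eta|/2$. In that region $r_j^2/|\eta|\le\nu\eta^2/r_j^2$. Also $|n|\le2\br l|k|$ and $|\vt_l'|\lesssim\vt_l/\br t$. For $k\neq0$ it follows that
\[
\p_tm+nr_j^2\p_\eta m\ge\frac{\vt_l\,r_j^2}{\big(k^2+(\eta-lr_j^2t)^2\big)^{1/2}}-L^C\br l^2\Big(\frac{\nu\eta^2}{r_j^2}+\frac1{\br t}\Big).
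\]
Up to powers of $L$, the first term on the right produces the contribution $D_{l,j}^2$ of the block $j$ to $D_l^2$. We differentiate $\sum_n\int m|\hat f_n|^2d\eta$ in time and use \eqref{fb} and \eqref{mb}. This gives
\begin{equation}\label{Dlj}
D_{l,j}^2\la\br l^2\cE^2+\int_0^T|\br{\nu\cL_gF-\mathfrak T+\mathfrak R,\chi_1\Phi}|\,dt,\qquad \Phi=\W^*\phi,\quad \phi=\frac{p\varphi_j\chi_2}{r_j\vr(r_j)}\,mf .
\end{equation}
Here $mf$ denotes the action of the multiplier on $f$. We have used $dy=p\,r\,dr/r_j^2$, and that $\p_\theta[K,\chi_1]$ is negligible.

It remains to bound the test function. By \eqref{W1} and \eqref{mb}, $\|\vr\br{\p_\theta}\Phi\|\la\br l^2\cE$. By the second bound in \eqref{W3},
\[
\|\vr\chi_1\Phi_n\|_{H^1_n}\la r_j^{-1}\|mf_n\|_{H^1_n(dy)} .
\]
We estimate the right side in two ways. Since $N/r_j\la\nu^{-1/3}$, the bound \eqref{mb} gives $\nu^{1/3}\|\vr\nabla(\chi_1\Phi)\|\la\br l^2\cE$. Alternatively, \eqref{fb} gives $\nu^{1/2}\|\vr\nabla(\chi_1\Phi)\|_{L^2L^2}\la\br l\cE$. Finally, multiplication by $e^{il'\Omega t}$ is a translation in $\eta$, up to a phase. So the first bound in \eqref{W4} gives, for every $l'\ne n$,
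\begin{align*}
\|r^2\vr\,e^{il'\Omega t}\chi_0\Phi_n\|_{H^{-1/2}_{n-l'}}&\la r_j\|e^{il'\Omega t}mf_n\|_{H^{-1/2}_{n-l'}(dy)}\\
&\la\br l\,\|r^2\vr^{-1}e^{il'\Omega t}\chi_2\tilde F_n\|_{H^{-1/2}_{n-l'}} .
\end{align*}
Hence $[\chi_1\Phi]\la\br lD$.

After an integration by parts, the viscous term in \eqref{Dlj} is $\la\br l^2\cE^2$. Lemmas \ref{lem:tr} and \ref{lem:reac} bound the other two terms by $L^C\br l^2(\kappa\cN^2+\cS\cN)$. Summing over $j$ and taking the supremum over $l$, we obtain
\begin{equation}\label{Dest}
D^2\la\cE^2+\kappa\cN^2+\cS\cN .
\end{equation}

\subsection{Proof of Propositions \ref{pro:aux}, \ref{pro:short} and \ref{pro:long}}\label{sec:close}

\begin{proof}[Proof of Proposition \ref{pro:aux}]
By \eqref{Eest} and \eqref{Dest}, $\cN^2\le L^C(\kappa\cN^2+\cS\cN)$ with $C$ independent of $C_1$. Fix $C_1=C+1$. Then $\cN\la\cS$, and Lemma \ref{lem:N} gives the conclusion. From now on, powers of $\kappa$ are absorbed in $\la$.
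\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:short}]
Let $T\le\nu^{-1/2}$ be maximal such that
\[
\|F^*/\vr\|_{L^\infty L^2}+\|u[F^*_{\ne}]\|_{L^2\cU}\le\kappa^2\nu^{1/2}\quad\text{on }[0,T].
\]
Split the velocity as
\begin{equation}\label{Vsplit}
V_1=u[\Theta],\qquad V_2=u[F^*_{\ne}]+\mathbf 1_{r\le r_\kappa}u[F^*_0],\qquad \Omega_3x^\perp=\mathbf 1_{r>r_\kappa}u[F_0^*].
\end{equation}
If $C_0$ is large, Proposition \ref{pro:lin} and \eqref{ell3} give (H1) and (H2). Proposition \ref{pro:aux} then bounds the left side, and $\cE$, by $L^C\nu^{1/6}\epsilon\le L^{C-C_0}\nu^{1/2}$. For large $C_0$ this is a strict improvement, so $T=\nu^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:long}]
By Propositions \ref{pro:lin} and \ref{pro:short}, $\|w(t_0)\|_Y\la\nu^{1/6}\epsilon$. We choose constants in the order $C_2$, $C_3$, $C_0$. We work on the largest time interval, within the windows $I_n$ with $t_n\le\nu^{-2}$, on which
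\begin{equation}\label{boot}
\|w_0(t)\|_Y+\|u_{\ne}\|_{L^2(t_n,t;\cU)}\le\nu^{1/2}L^{-C_3}\qquad(t\in I_n).
\end{equation}

\emph{Step 1: one window.} Take a subinterval $[t',t'']$ of $I_n$ and freeze the background at $t'$. The function $F_{\ne}$ solves \eqref{aux} on the nonzero modes, with $\Theta=S_2=0$, $V=u$ and $S_1=-\cT_{u_{\ne}}F_0$. Its first moments vanish. For large $C_3$, \eqref{boot} and the splitting \eqref{Vsplit} give (H1). Let $\cE$ be the energy of $F_{\ne}$ on $[t',t'']$. The radial part solves
\begin{equation}\label{rad}
\p_tw_0=\nu\cL w_0-(u_{\ne}\cdot\nabla w_{\ne})_0,\qquad \|(u_{\ne}\cdot\nabla w_{\ne})_0\|_{L^1Y}\lesssim\nu^{-1/2}\|u_{\ne}\|_{L^2\cU}\,\cE .
\end{equation}
Testing the equation for $F_0$ against $\vr^{-2}F_0$ gives
\[
\nu^{1/2}\|(\nabla F_0,F_0)/\vr\|_{L^2L^2}\lesssim L^{C_2}\sup\|w_0\|_Y+\nu^{-1/2}\|u_{\ne}\|_{L^2\cU}\,\cE .
\]
Hence $\|S_1/\vr\|_{L^1L^2}\lesssim L^{C_2-C_3}(\|u_{\ne}\|_{L^2\cU}+\cE)$. For large $C_3$ this term is absorbed in Proposition \ref{pro:aux}. We obtain
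\begin{equation}\label{win}
\cE+\nu^{1/4}\|\chi_1w_{\ne}\|_{L^2Y}+\|u_{\ne}\|_{L^2\cU}\le L^{C'}\|w_{\ne}(t')\|_Y,
\end{equation}
with $C'$ independent of $C_2$.

\emph{Step 2: contraction.} Let $z_n=\|w_{\ne}(t_n)\|_Y$. We show by induction that
\begin{equation}\label{zn}
z_n\le2^{-n}z_0+2e^{-L^2/50}\epsilon .
\end{equation}
The quotient $f=w/G$ solves
\[
\p_tf+U\cdot\nabla f=\p_\theta\psi\,(h+\tfrac12f)+\nu(\Delta-\tfrac12x\cdot\nabla)f .
\]
By \eqref{ell3}, Propositions \ref{pro:lin} and \ref{pro:short}, \eqref{win} and the induction hypothesis,
\[
\int_0^{t_{n+1}}\|\p_\theta\psi\|_{L^\infty}dt\la\nu^{-1/3}\epsilon .
\]
This is at most $1$ for large $C_0$. The comparison principle gives $|w|\la\nu^{-1/3}\epsilon\,G$. So $\|(1-\chi_1)w\|_Y$ is a negligible multiple of $\epsilon$ on $I_n$. By \eqref{win} on $I_n$, some $t'\in I_n$ satisfies $\|\chi_1w_{\ne}(t')\|_Y\le L^{C'-C_2/2}z_n$. Apply \eqref{win} again on $[t',t_{n+1}]$. With $C_2=4C'+2$ we get $z_{n+1}\le\frac12z_n+e^{-L^2/50}\epsilon$, which proves \eqref{zn}.

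\emph{Step 3: the radial part.} By \eqref{rad}, \eqref{win}, \eqref{zn} and Lemma \ref{lem:heat},
\[
\|w_0(t)\|_Y\la\nu^{1/6}\epsilon+\nu^{-1/2}\sum_nz_n^2\la\nu^{1/6}\epsilon .
\]
Together with \eqref{win}, this improves \eqref{boot} when $C_0$ is large. The estimates on $I_n$ follow.

\emph{Step 4: $t\ge\nu^{-2}$.} The function $w_0$ and the source in \eqref{rad} have zero integral. On such functions $\|e^{\tau\cL}\|_{X\to X}\le e^{-\tau/2}$. So \eqref{rad} and \eqref{zn} give $\|w(\nu^{-2})\|_X\le e^{-L^2/55}\epsilon$. Now freeze the background at its limit, so that $g=(h_\infty G)^{1/2}$. Then $\cL_g=\Delta-r^2/16+1/2$, which is negative definite on $g^\perp$, and $|q_d|\lesssim e^{-\nu t/2}\br rq$. By \eqref{Feq} and \eqref{ell3},
\[
\tfrac12\tfrac d{dt}\|F\|^2\le-c\nu\|F\|_{H^1}^2+Ce^{-\nu t/2}\|F\|^2+C\|F\|\,\|F\|_{H^1}^2 .
\]
Both $\|F\|$ and $e^{-\nu t/2}$ are much smaller than $\nu$ at $t=\nu^{-2}$. Hence $\|F\|$ decays exponentially at a rate comparable to $\nu$.
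\end{proof}

\section{Analysis of the Linear Equation}\label{sec:linear}

\subsection{Limiting Absorption}
Let $\gamma=e^{-r^2/16}$ and $\|f\|_-=\|r^2\gamma f\|_{H_k^{-1}}$. We use the following theorem of Kato (\cite{Ka}, \cite[Theorems XIII.24, XIII.25]{RS}). Let $H_1$ be self-adjoint and $B$ bounded. If $\|B(H_1-c)^{-1}B^*\|\le M$ for all $c\notin\R$, then $\int_\R\|Be^{-iH_1t}f\|^2dt\le CM\|f\|^2$. If this holds for two operators $H_1$ and $H_2$, and $|\br{(H_1-H_2)f,\phi}|\le C\|Bf\|\|B\phi\|$, then $e^{iH_1t}e^{-iH_2t}$ and its adjoint converge strongly as $t\to\infty$. The limit is unitary and intertwines $H_1$ and $H_2$.

\begin{lemma}\label{lem:free}
Let $|\beta|+|\p_s\beta|\le\mu$ and $c\notin\R$. With all norms taken in the variable $s$,
\[
\Big|\int\frac{\beta\,\Psi\bar\Phi}{\Omega-c}\,ds\Big|\lesssim\|\Psi\|_{H^1}\|\Phi\|_{H^1}^{1/2}\|\Phi\|_{L^2}^{1/2}+\|\Phi\|_{H^1}\|\Psi\|_{H^1}^{1/2}\|\Psi\|_{L^2}^{1/2}.
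\]
\end{lemma}
\begin{proof}
Write $\beta/(\Omega-c)=-(\beta/\mu)\,\p_s\log(\Omega-c)$. On an interval $I$ of length $2$, the function $\mu=-\p_s\Omega$ is comparable to a constant. Changing variables to $\Omega$, we see that $\log(\Omega-c)$ is within $O(1)$ of a constant in $L^2(I)$, uniformly in $c$ and $I$. Take a partition of unity subordinate to such intervals, subtract these constants, and integrate by parts. Finally, use $\sum_I\|\Phi\|^2_{L^\infty(I)}\lesssim\|\Phi\|_{H^1}\|\Phi\|_{L^2}$.
\end{proof}

\begin{lemma}\label{lem:LAP}
Uniformly in $|k|\ge2$,
\[
\int_\R\big(\|e^{-i\Omega t}f\|_-^2+\|e^{-iHt}f\|_-^2\big)\,dt\lesssim\|f\|^2 .
\]
\end{lemma}
\begin{proof}
For $\Omega$ this follows from Lemma \ref{lem:free} and Kato's theorem. For $H$, let $c=c_1+ic_2$. By symmetry we may take $c_2>0$. Consider the Rayleigh form
\[
Q(\Psi,\Phi)=(\Psi,\Phi)_{H^1_k}-\int\frac{r^2q}{\Omega-c}\Psi\bar\Phi\,ds .
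\]
We claim that, uniformly in $c$ and $k$,
\begin{equation}\label{infsup}
\|\Psi\|_{H^1_k}\lesssim\mathfrak q:=\sup\{|Q(\Psi,\Phi)|:\|\Phi\|_{H^1_k}\le1\}.
\end{equation}
Assume the claim, and let $f=(H-c)^{-1}\gamma\phi$ and $\psi=\G_k(r^2gf)$. Then $f=(g\psi+\gamma\phi)/(\Omega-c)$, and $Q(\psi,\Phi)=\int r^2g\gamma\,\phi\bar\Phi\,(\Omega-c)^{-1}ds$. Lemma \ref{lem:free} gives first $\|\psi\|_{H^1_k}\lesssim\|\phi\|_{H^1_k}$, and then $\|f\|_-\lesssim\|\phi\|_{H^1_k}$. This is the hypothesis of Kato's theorem.

We now prove \eqref{infsup}. By Lemma \ref{lem:free}, $Q$ is uniformly bounded and
\begin{equation}\label{gard}
\Re Q(\Psi,\Psi)\ge\tfrac12\|\Psi\|_{H^1_k}^2-C\|\Psi\|^2_{L^2(ds)} .
\end{equation}
This settles large $|k|$, so we may fix $k$. For real $\lambda$, the function $y=r(\Omega-\lambda)$ solves $-y_{ss}+y=r^2q(\Omega-\lambda)^{-1}y$. For $0\le\lambda<\Omega_c$ it is positive on $\{\Omega>\lambda\}$. The ground state substitution therefore gives
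\begin{equation}\label{hardy}
\int_{\Omega>\lambda}\frac{r^2q}{\Omega-\lambda}|\Psi|^2ds\le\|\Psi\|_{H^1_1}^2 ,
\end{equation}
provided $\Psi$ vanishes at the point where $\Omega=\lambda$. There is no such point if $\lambda=0$. We distinguish three cases, using small constants $\lambda_0$ and $\delta_0$ chosen in this order.

\emph{Case 1: $c_1\le\lambda_0$.} Fix a small $\delta>0$. By Lemma \ref{lem:free}, for large $R$ the part $r^2q(1-\zeta(r/R))$ of the potential contributes at most $\delta\|\Psi\|^2_{H^1_1}$. If $\lambda_0$ is small, then $\Re(\Omega-c)^{-1}\le(1+\delta)/\Omega$ for $r\le2R$. By \eqref{hardy} with $\lambda=0$,
\[
\Re Q(\Psi,\Psi)\ge(k^2-1)\|\Psi\|^2_{L^2(ds)}-2\delta\|\Psi\|^2_{H^1_k}.
\]
Since $k^2-1\ge3$, a convex combination with \eqref{gard} shows that $Q$ is coercive.

\emph{Case 2: $c_2\ge\delta_0(\Omega_c-c_1)$.} Here $\Re(\Omega-c)^{-1}\le\delta_0^{-1}\Im(\Omega-c)^{-1}$. Hence $\|\Psi\|_{H^1_k}^2\le(1+\delta_0^{-1})|Q(\Psi,\Psi)|$.

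\emph{Case 3: $\lambda_0<c_1<\Omega_c$ and $c_2<\delta_0(\Omega_c-c_1)$.} Let $\Omega(s_1)=c_1$. Then $s_1$ is bounded above, so $r^2q\approx\mu\approx\Omega_c-c_1$ on $|s-s_1|\le1$. Put $\ell=c_2/(\Omega_c-c_1)<\delta_0$. On $|s-s_1|\le\ell$ we have $\Im(r^2q/(\Omega-c))\gtrsim1/\ell$. So the mean of $|\Psi|^2$ on that interval is $\lesssim|\Im Q(\Psi,\Psi)|$, and
\[
|\Psi(s_1)|^2\lesssim\mathfrak q\|\Psi\|_{H^1_k}+\delta_0\|\Psi\|_{H^1_k}^2 .
\]
Let $\Psi_1=\Psi-\Psi(s_1)e^{-|s-s_1|}$. We have $\Re(\Omega-c)^{-1}\le\mathbf 1_{\Omega>c_1}(\Omega-c_1)^{-1}$. So \eqref{hardy} and \eqref{gard} give $\Re Q(\Psi_1,\Psi_1)\gtrsim\|\Psi_1\|_{H^1_k}^2$. Hence $\|\Psi\|_{H^1_k}\lesssim\mathfrak q+|\Psi(s_1)|$. The constants here do not depend on $\delta_0$, so \eqref{infsup} follows for small $\delta_0$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:W}}
Let $A_\tau=e^{-i\tau\Omega}Ae^{i\tau\Omega}=A-i\tau v$ and $\tn f=\|f\|+\|A_\tau f\|$. We will repeatedly use the identity
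\begin{equation}\label{tv}
i\tau vf=Af-A_\tau f .
\end{equation}
Kernels are written for the unknown $rf\in L^2(ds)$.

\smallskip
\emph{Step 1: construction for $|k|\ge2$.} The function $g/\gamma$ is a multiplier on $H^{\pm1}_k$. Hence $|\br{Kf,\phi}|\lesssim\|f\|_-\|\phi\|_-$. By Lemma \ref{lem:LAP} and Kato's theorem, $\W_t=e^{i\Omega t}e^{-iHt}$ converges strongly to a unitary $\W$ with $\W H=\Omega\W$, and $\W_t^*\to\W^*$. Moreover,
\[
\W-I=i\int_0^\infty e^{i\Omega t}Ke^{-iHt}dt,\qquad \W^*-I=(I-\W)\W^* .
\]
The function $e^{r^2/32}g/\gamma$ is also a multiplier, so Lemma \ref{lem:LAP} gives the second bound in \eqref{W1}. The first follows from \eqref{Kform} and the relation
\begin{equation}\label{inter}
\W(\vr_\delta^2+K)=\vr_\delta^2\W .
\end{equation}

\emph{Step 2: bounded operators.} Uniformly in $\delta\in[0,1]$, the operators
\[
K\vr_\delta^{-2},\qquad \vr_\delta^{-2}K,\qquad A\vr_\delta^{-2}K,\qquad Kv^{-1}A
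\]
are bounded on $L^2$. Indeed, after an integration by parts in the last one, their kernels are $O(e^{|s-s'|}e^{-|k||s-s'|})$. By \eqref{tv},
\begin{equation}\label{tK}
\|\tau Kf\|\lesssim\tn f .
\end{equation}
Next, $1+K\vr_\delta^{-2}$ has a uniformly bounded inverse. The solution of $f+K\vr_\delta^{-2}f=f_1$ is $f=f_1-g\psi$, where
\[
(k^2-\p_s^2+r^2q\vr_\delta^{-2})\psi=r^2g\vr_\delta^{-2}f_1 .
\]
The potential is nonnegative, so $|g\psi|\le K\vr_\delta^{-2}|f_1|$ by the maximum principle. By duality, $1+\vr_\delta^{-2}K$ also has a uniformly bounded inverse.

\emph{Step 3: the commutator with $A$.} Write $\G=\G_k$. Direct computation gives
\[
[A,K]f=\gamma\big(b_2[\p_s\G,b_1]-b_1[\p_s\G,b_2]+b_3\G b_1+b_1\G b_4\big)(r^2\gamma f),
\]
where
\[
b_1=\frac g\gamma,\qquad b_2=\frac{vb_1}\mu,\qquad b_3=\frac{Ag}\gamma,\qquad b_4=\frac{\p_s(gv/p)}{r^2\gamma}
\]
all lie in $W^{4,\infty}(ds)$. The operator $[\p_s\G,b]=b'\G+\p_s\G(2b'\p_s+b'')\G$ maps $H_k^{-1}$ to $H^1_k$. Therefore $\mathcal R=[A,K]-K$ satisfies $|\br{\mathcal Rf,\phi}|\lesssim\|f\|_-\|\phi\|_-$.

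Let $\tilde H=v+K$. It is bounded on the maximal domain of $A$, and $[A,\tilde H]=\tilde H+\mathcal R$. Since $\W_t=e^{-itv}e^{it\tilde H}$, Duhamel's formula gives
\[
[A,\W_t]=it\,e^{-itv}Ke^{it\tilde H}+ie^{-itv}\int_0^te^{i(t-t')\tilde H}\mathcal Re^{it'\tilde H}dt' .
\]
By Lemma \ref{lem:LAP}, the integral is bounded on $L^2$ uniformly in $t$. For fixed $f$ and $\phi$, the function $\br{Ke^{it\tilde H}f,e^{itv}\phi}$ is integrable in $t$. So its product with $t$ tends to zero along a sequence $t\to\infty$. Taking $\phi\in C_c^\infty$ and passing to the limit, we find that $\W$ preserves the domain of $A$ and that $[A,\W]$ is bounded on $L^2$. The same argument applies to $[A,\W_t^*]=-\W_t^*[A,\W_t]\W_t^*$, so $[A,\W^*]$ is bounded too.

\emph{Step 4: oscillations.} We have $[v,\W]=\W K$ and $[v,\W^*]=-K\W^*$. The first identity and \eqref{tK} give $\tn{\W f}\lesssim\tn f$. For the second, \eqref{inter} yields $(1+Kv^{-1})K\W^*=Kv^{-1}\W^*v$. By \eqref{tv} and Steps 2 and 3,
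\[
\|\tau K\W^*f\|\lesssim\|Kv^{-1}\W^*(Af-A_\tau f)\|\lesssim\tn f .
\]
Hence $\tn{\W^*f}\lesssim\tn f$.

\emph{Step 5: weights.} By \eqref{inter}, for $\delta\in(0,1]$,
\[
\vr_\delta^{-2}\W\vr_\delta^2=\W(1+\vr_\delta^{-2}K)^{-1},\qquad \vr_\delta^{-2}\W^*\vr_\delta^2=(1+\vr_\delta^{-2}K)\W^* .
\]
Step 2 gives $\tn{\vr_\delta^{-2}Kf}\lesssim\|f\|+\|\tau Kf\|$. With \eqref{tK}, this shows that $1+\vr_\delta^{-2}K$ is bounded for $\tn\cdot$. So is its inverse. Indeed, if $f=(1+\vr_\delta^{-2}K)^{-1}f_1$, then $f=f_1-\vr_\delta^{-2}Kf$ and $Kf=(1+K\vr_\delta^{-2})^{-1}Kf_1$.

Thus \eqref{W2} holds for the weights $\varpi=\vr_\delta^{-2}$. It holds for $\delta=0$ by monotone convergence, and $\delta=1$ gives $\varpi\approx1$. Since $|A\log\vr_\delta|\le1/2$, Stein's interpolation theorem gives \eqref{W2} for $\varpi=(\vr_0\vr_\delta)^{-1}$, and in particular for $\vr_0^{-1}$. The weight $\vr_\delta/\vr_0\approx1+\delta\vr_0^{-1}$ follows by addition.

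\emph{Step 6: $|k|=1$.} We adapt the operator of \cite{LWZ} to a general profile. Let $P=\int_0^r\rho^3q\,d\rho=-r^3\Omega'$ and $m=\int_0^r\rho^2gf\,d\rho$. Define
\[
\W f=f-B_1f=\frac P{r^2g}\Big(\frac mP\Big)',\qquad B_1f=\frac{rg\,m}P .
\]
Then $r|\W f|^2=r|f|^2-(|m|^2/P)'$. So $\W^*\W$ is the orthogonal projection onto $\mathsf e^\perp$. The range of $\W$ is closed and contains $C_c^\infty$, hence $\W\W^*=I$.

The stream function satisfies $(\psi/r)'=-m/r^3$. Differentiating, one checks that replacing $f$ by $Hf$ replaces $m$ by $\Omega m-P\psi/r$. Moreover,
\[
(\Omega m/P-\psi/r)'=\Omega\,(m/P)' .
\]
This proves $\W H=\Omega\W$. Since $\Omega m-P\psi/r\to0$ at infinity, the range of $H$ is orthogonal to $\mathsf e$, so $H\mathsf e=0$. The first bound in \eqref{W1} follows as in Step 1.

The kernel of $B_1$ is $\mathbf 1_{r'<r}(r'/r)^2g(r)g(r')/p(r)$. This gives the second bound in \eqref{W1}. It also shows that $B$ and $AB$ are bounded on $L^2$ for $B\in\{B_1,B_1^*\}$, which is \eqref{W2} for $\varpi=1$ and $\tau=0$. Now let $\varpi=(\vr_0\vr_\delta)^{-1}$. Conjugate the operators
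\[
B,\qquad AB,\qquad vBv^{-1},\qquad vBv^{-1}A
\]
by $\varpi$, integrating by parts in the last one. Each becomes a bounded multiplication operator plus an operator whose kernel is bounded by a multiple of \eqref{schur}. For $B_1$ this uses $\varpi(r)/\varpi(r')\lesssim\br rr'/r$ when $r'<r$. For $B_1^*$ it uses $\varpi(r)/\varpi(r')\lesssim r'\vr_\delta(r')/(r\vr_\delta(r))$ when $r<r'$. By \eqref{tv},
\[
A_\tau Bf=ABf-vBv^{-1}(Af-A_\tau f),
\]
and \eqref{W2} follows for this weight. The weight $\vr_\delta/\vr_0$ is again obtained by addition. \qed

\subsection{Proof of Proposition \ref{pro:lin}}
Let $F^E=w^E/g$, $\epsilon_l=\epsilon l^{-8}$ and $T=\nu^{-1/2}$.

\smallskip
\emph{Step 1: the profile.} Integrating by parts in $\theta$, we find
\[
|l|\,|F^E_l(0)|+|AF^E_l(0)|\lesssim\epsilon_l\,r\br r^{12}g .
\]
With $\varpi=(\vr_0\vr_*)^{-1}$, it follows that $|l|\|\varpi F^E_l(0)\|+\|\varpi AF_l^E(0)\|\la\epsilon_l$. By the moment condition, $F^E_{\pm1}(0)\perp\mathsf e$. Hence, for every $l\ne0$,
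\[
F_l^E(t)=\W^*e^{-il\Omega t}\tilde b_l,\qquad \tilde b_l=\W F_l^E(0).
\]
Apply \eqref{W2} to $\W$ with $\tau=0$, and to $\W^*$ with $\tau=lt$. With $b_l=\chi_1e^{il\Omega t}F^E_l$, we get for all $t\ge0$
\begin{equation}\label{bl}
\|\vr_*^{-1}\chi_2\tilde b_l\|_{H^1_l}+\|\vr_*^{-1}b_l\|_{H^1_l}\la\epsilon_l .
\end{equation}
By \eqref{W1}, $\|e^{r^2/32}F^E(t)\|\lesssim\epsilon$. So $(1-\chi_0)F^E$ is negligible, and so is $F^*(0)$.

The form \eqref{form} holds with $a_l=d_lb_l$. For $r\le4L$ we have $r\la|\Omega'|$, and hence
\[
|d_l|+|\p_sd_l|\lesssim1,\qquad \vr_*^j(|d_l|+|\p_sd_l|)\la(\vt^{3/2}+r_*)^j\quad(j=1,2).
\]
Also $r_*\lesssim\vt^{3/2}$ on $[0,T]$. Together with \eqref{bl}, this proves the bounds on $a_l$ and on $w^{\rm lin}$. The bound on $u[\Theta]$ follows from \eqref{ell2}.

\emph{Step 2: integrated decay.} Let $\phi$ be supported in $r\le2L$. We claim that
\begin{equation}\label{pl}
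\|t\br{F_l^E(t),\phi}\|_{L^2(0,T)}\la\epsilon_l\|\phi\|_{H^1_1}.
\end{equation}
Put $\tilde\phi=\W\phi$. Then $\|\chi_2\tilde\phi\|_{H^1_1}\la\|\phi\|_{H^1_1}$ by \eqref{W3}, and $(1-\chi_2)\tilde\phi$ is negligible. Moreover,
\[
\br{F^E_l,\phi}=\int e^{-il\Omega t}\,\tilde b_l\,\overline{\tilde\phi}\;p^{-1}dv .
\]
The block $\varphi_*$ contributes $\la r_*^3\epsilon_l\|\phi\|_{H^1_1}$ at each time, and $T^{3/2}r_*^3=1$. On the remaining blocks, the amplitude
\[
\beta=(1-\varphi_*)\chi_2^2\,\tilde b_l\,\overline{\tilde\phi}\,p^{-1}
\]
satisfies $\|\p_v\beta\|_{L^2(dv)}\la\|\vr_*^{-1}\beta\|_{H^1_1}\la\epsilon_l\|\phi\|_{H^1_1}$, because $H^1(ds)$ is an algebra. An integration by parts and Plancherel's theorem in $t$ give \eqref{pl}.

If $\phi$ depends on $t$, write $\phi(t)=\phi(t')+\int_{t'}^t\p_t\phi$ on each dyadic interval $[t',2t']$ and use Minkowski's inequality. On that interval, \eqref{pl} then holds with $\|\phi\|_{H^1_1}$ replaced by $\sup(\|\phi\|_{H^1_1}+t\|\p_t\phi\|_{H^1_1})$. There are $O(L)$ such intervals in $[1,T]$, and the range $t\le1$ is trivial.

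We apply this with $\phi=\chi_0g\,\G_l(s,\cdot)$ multiplied by $d_l$, by $1$, or by $d_l-1$. Note that $\|\G_l(s,\cdot)\|_{H^1_1}\lesssim1$. Let $\varsigma(t)=\min(1,\nu t^3)$. The functions $d_l-1$ and $t\p_td_l$, and their $s$-derivatives, are $O(l^2\varsigma)$. So, uniformly in $r$ and with norms in $L^2(0,T)$,
\begin{equation}\label{pl2}
\|t\psi_l[\Theta](r)\|+\|t\psi_l[\chi_0F^E](r)\|+l^{-2}\Big\|\frac t\varsigma\,\G_l\big(r^2g(d_l-1)\chi_0F^E_l\big)(r)\Big\|\la\epsilon_l .
\end{equation}
For $l=\pm1$ we have $F_l^E\perp\mathsf e$, so $\br{\Theta_l,\mathsf e}=\br{F_l^E,\chi_0(d_l-1)\mathsf e}$ up to a negligible term. Since $\int xgF^*=-\int xg\Theta$, the same argument gives
\[
\Big\|\int xgF^*dx\Big\|_{L^2_t}\la\epsilon\sup_t\frac{\varsigma}{t}\lesssim\nu^{1/3}\epsilon .
\]

\emph{Step 3: the residual.} We insert $\Theta$ in \eqref{Feq} and estimate each term with the weight $\vr_*^{-1}\ge\vr^{-1}$. We use
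\[
\|\br r^Cg/\vr_*\|+\|\chi_0/\vr_*\|\la1,\quad \|\varsigma/t\|_{L^2_t}\lesssim\nu^{1/6},\quad \|\vt^{3/2}\|_{L^2_t}\lesssim\nu^{-1/6},\quad \int_0^T\nu t\,\vt^{3/2}dt\lesssim\nu^{1/4}.
\]

\emph{The inviscid part.} Up to a negligible term, the $l$-th mode of $\p_t\Theta+\p_\theta H\Theta$ equals
\[
-\nu l^2t^2\Omega'^2\Theta_l+il\Big((d_l-1)K\chi_0F_l^E-K\big((d_l-1)\chi_0F_l^E\big)\Big).
\]
By \eqref{pl2}, the second term is $\la\nu^{1/6}|l|^3\epsilon_l$ in weighted $L^1L^2$. The first term cancels against the diffusion.

\emph{The viscous part.} With $\mathbf a=\chi_0a_le^{il\theta}$ and $\tau=lt$,
\[
\Delta(e^{-i\tau\Omega}\mathbf a)=\dv(e^{-i\tau\Omega}\nabla\mathbf a)-i\tau e^{-i\tau\Omega}(\Omega'\p_r\mathbf a+\mathbf a\Delta\Omega)-\tau^2\Omega'^2e^{-i\tau\Omega}\mathbf a .
\]
The last term gives the cancellation just mentioned. The first defines $S_2=\nu\sum_le^{-i\tau\Omega}\nabla\mathbf a$, and
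\[
\nu^{-1/2}\|S_2/\vr_*\|_{L^2L^2}\la(\nu T)^{1/2}\epsilon=\nu^{1/4}\epsilon .
\]
The middle term and the lower order terms of $\cL_g$, multiplied by $\nu$, have weighted $L^2$ norm $\la\nu(1+|l|t\vt^{3/2})\epsilon_l$. They contribute $\la\nu^{1/4}\epsilon$.

\emph{The drift.} By \eqref{drift}, the two drift terms have weighted $L^2$ norms $\la\nu t\vt^{3/2}\epsilon$ and $\la\nu\epsilon$. They contribute $\la\nu^{1/4}\epsilon$.

\emph{The nonlinear part.} Use \eqref{split} with $u=u[\Theta]$. In weighted $L^1L^2$, the first sum is
\[
\la\|u[\Theta]\|_{L^1L^\infty}\sup_t\sum_l\|\vr_*^{-1}a_l\|_{H^1_l}\la\epsilon^2 .
\]
For the second sum, $\|a_l\|_{L^\infty}\la\epsilon_l\vt^{3/2}$, and \eqref{pl2} gives $\|t\chi_0\vr_*^{-1}\p_\theta\psi[\Theta]\|_{L^2L^2}\la\epsilon$. So it is $\la\nu^{-1/6}\epsilon^2\le\nu^{1/6}\epsilon$.

Summing over $l$, we obtain $\cS\la\nu^{1/6}\epsilon$. \qed

\end{document}
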